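\documentclass[letterpaper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\RP{\mathbb{RP}}
\def\FF{\mathcal F}
\def\AA{\mathcal A}
\def\tX{\tilde X}
\def\bL{\bar L}
\let\epsilon\varepsilon
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[The Betti numbers of primitive patchworks]{The Betti numbers of primitive patchworks\\in smooth real toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the mod~$2$ Betti numbers of all hypersurfaces obtained by primitive patchworking in smooth projective real toric varieties. They differ from sums of Hodge numbers by the ranks of a twisted Steenrod square on the face ring of the triangulation and by a term coming from the ambient variety. This extends Haas' criterion for maximal curves to all dimensions. We also show that the degeneration conjecture of Renaudineau and Shaw fails in $\RP^n$ for every $n\ge4$.
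\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a smooth lattice polytope of dimension $n\ge2$, placed at height~$1$ in $\R^{n+1}$, and let $X$ be the real locus of its toric variety $X_\C$. Choose a unimodular triangulation $T$ of $P$, with vertex set $V$, and a sign distribution $\epsilon\colon V\to\Z_2$. Viro's patchworking construction turns these data into a closed hypersurface $H\subset X$, called a \emph{primitive patchwork}. If $T$ is convex, then the pair $(X,H)$ is homeomorphic to the one given by the real locus of a smooth algebraic hypersurface with Newton polytope $P$, see \cite{Viro} or \cite[Ch.~11]{GKZ}. For any $T$ we write $H_\C\subset X_\C$ for a smooth complex hypersurface in the linear system of $P$, and we set
\[
\eta_q=\sum_p h^{p,q}(H_\C).
\]
Betti numbers $b_q$ are taken with coefficients in $\Z_2$.

For $n=2$, Haas \cite{Haas} characterized the signs for which the curve $H$ is maximal. In any dimension, Bertrand \cite{Bertrand} computed the Euler characteristic of $H$, and Renaudineau--Shaw \cite{RS} proved Itenberg's conjecture $b_q(H)\le\eta_q$. Their proof uses a spectral sequence that starts from tropical homology, and they conjectured that it degenerates at the second page. They also computed its differential for curves. Chenal related the conjecture to a real Lefschetz property \cite{Chenal1} and studied when the bound for $b_0$ is attained \cite{Chenal2}. For Calabi--Yau varieties, Arg\"uz--Prince \cite{AP}, Matessi \cite{Matessi} and Matessi--Renaudineau \cite{MR} described certain differentials in terms of the mirror.

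Here we give a formula for all Betti numbers of all primitive patchworks. It is written in terms of the real toric variety of the fan over $T$, whose mod~$2$ cohomology ring is a quotient of the face ring of $T$, see \cite[Sec.~3.2 and~4]{Franz}.

Let $S=\Z_2[T]$ be this face ring, with generators $x_v$ of degree~$1$ for $v\in V$, and write $x_\sigma=\prod_{v\in\sigma}x_v$. A simplex of $T$ is \emph{interior} if it does not lie in $\partial P$. The monomials $x_\sigma$ with $\sigma$ interior generate an ideal $I\subset S$. Every homomorphism $a\colon\Z^{n+1}\to\Z_2$ gives a linear form
\[
\theta_a=\sum_{v\in V}a(v)\,x_v .
\]
There is a unique linear map $\int\colon I^{n+1}\to\Z_2$ on the part of degree $n+1$ that vanishes on all $\theta_aI^n$ and has the value $1$ on $x_\sigma$ for each $n$-simplex $\sigma$. Let $\Sq$ be the derivation of $S$ with $\Sq x_v=x_v^2$. We identify $\epsilon$ with $\sum_v\epsilon(v)\,x_v$ and define
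\begin{equation}\label{eq:D}
D\,f=\Sq f+\epsilon f .
\end{equation}
For $0\le q\le n-2$ consider the matrix
\begin{equation}\label{eq:B}
B_q=\Bigl(\,\int x_{\sigma'}\,D\,x_\sigma\Bigr)_{\sigma,\sigma'},
\end{equation}
where $\sigma$ and $\sigma'$ run through the interior simplices with $q+1$ and $n-1-q$ vertices, respectively. Let $r_q$ be its rank. For $0\le q\le(n-1)/2$ let $k_q$ be the dimension of the kernel of $H^q(X)\to H^q(H)$. Outside these ranges we set $r_q=0$ and $k_q=0$.

\begin{theorem}\label{thm:main}
The Betti numbers of a primitive patchwork are
\[
b_q(H)=\eta_q-(r_{q-1}+r_q)-(k_q+k_{q+1})-(k_{n-1-q}+k_{n-q}).
\]
If $n=2$, or if $H$ is of odd degree in $\RP^n$, then all $k_q$ vanish.
\end{theorem}

The numbers $k_q$ can also be read off from the face ring (Remark~\ref{rem:k}). They are bounded by the Betti numbers of $X$, however large $P$ is.

We call $H$ \emph{maximal} if its Betti sum equals that of $H_\C$. For convex $T$ this is the usual notion of an M-variety. Summing over $q$ gives Haas' theorem in all dimensions.

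\begin{corollary}\label{cor:haas}
The Betti sum of $H$ falls short of that of $H_\C$ by $2\sum_q r_q+4\sum_q k_q$. Hence $H$ is maximal if and only if all matrices $B_q$ vanish and $H^q(X)\to H^q(H)$ is injective for $q\le(n-1)/2$.
\end{corollary}

The vanishing of the $B_q$ is an explicit system of affine-linear equations for the signs. For $n\ge3$ it is a strong restriction on $T$ (Proposition~\ref{prop:obstruction}). We do not decide for which polytopes it can be met. In particular, we do not prove the existence of maximal hypersurfaces of all degrees in $\RP^n$, announced by Itenberg--Viro; compare \cite{IV} and \cite{Demory}.

\medbreak

Smooth toric varieties are themselves maximal \cite{BFMvH}, \cite{Franz}. One might hope that patchworks inherit enough of the ambient cohomology for the $k_q$ to vanish, and the conjecture of Renaudineau--Shaw implies this for $q<(n-1)/2$. In fact every conceivable value occurs in projective space. Let $w$ be the generator of $H^1(\RP^n)$.

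\begin{theorem}\label{thm:counter}
Let $n\ge3$ and $0\le\ell\le(n-1)/2$. There is a primitive patchwork $H\subset\RP^n$, given by a convex triangulation, on which $w^q$ is non-zero exactly for $q\le\ell$. Its Renaudineau--Shaw spectral sequence has a non-zero differential on page $n-2q$ whenever $\ell<q<(n-1)/2$.
\end{theorem}

For $\ell=0$ and $q=1$ we get a non-zero differential on page $n-2$. So the conjecture is false for every $n\ge4$, and there is no page at which the spectral sequence degenerates in all dimensions.

\smallskip

Section~\ref{sec:prelim} recalls patchworking and sets up the filtrations and face rings we need. Theorem~\ref{thm:main} is proved in Section~\ref{sec:betti}. Maximality and Theorem~\ref{thm:counter} are the subject of Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

All (co)homology has coefficients in $\Z_2$. Faces of $P$ are non-empty, and $P$ is a face of itself. The number of vertices of a simplex $\sigma$ is $|\sigma|$.

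\subsection{Patchworks}

For a face $G$ of $P$ let $M_G$ be the mod~$2$ reduction of the lattice $\Z^{n+1}\cap\R G$, and let $L_G$ be its dual. The height function gives a non-zero element $h\in L_G$, and we put $\bL_G=L_G/h$. For a facet $F$ of $P$ let $\nu_F\in L_P$ be the non-zero element vanishing on $M_F$. Since $P$ is smooth, the $\nu_F$ with $F\supset G$ form a basis of the kernel of $L_P\to L_G$, and likewise of the kernel of $\bL_P\to\bL_G$.

Let $\tX$ be the quotient of $P\times L_P$ in which $(y,a)$ and $(y,a')$ are identified if $y$ lies in a face $G$ such that $a=a'$ on $M_G$. Translation by $h$ is a free involution of $\tX$, and the quotient is the closed $n$-manifold $X$.

The triangulation $T$ decomposes both spaces into simplices. If $G(\sigma)$ is the smallest face containing $\sigma\in T$, then the copies of $\sigma$ in $\tX$ are the pairs $(\sigma,a)$ with $a\in L_{G(\sigma)}$. The vertex $(v,a)$ has the sign $\epsilon(v)+a(v)$, and $h$ reverses all signs. In each simplex that has vertices of both signs, take the points whose barycentric coordinates at the vertices of either sign add up to $1/2$. These cells form a closed PL hypersurface of $\tX$, whose image in $X$ is $H$. It is non-empty because each edge has a copy with two different signs.

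Let $K\subset\tX$ consist of the simplices all of whose vertices have the sign~$1$. It projects isomorphically onto the subcomplex of $X$ formed by the simplices that miss $H$, and we regard it as a subcomplex of both spaces. The complement $X\setminus H$ deformation retracts onto $K$, and $\tX\setminus K$ onto $hK$.

\begin{lemma}\label{lem:HK}
Let $t_j$ be the rank of $H^j(X)\to H^j(K)$. Then $t_j$ is the dimension of the kernel of $H^{n-j}(X)\to H^{n-j}(H)$, and
\[
b_q(H)=\bigl(b_q(K)-t_q\bigr)+\bigl(b_{q+1}(X)-t_{q+1}\bigr),\qquad \chi(H)=\chi(K)-\chi(X).
\]
\end{lemma}

\begin{proof}
Lefschetz duality identifies $H_j(X\setminus H)\to H_j(X)$ with $H^{n-j}(X,H)\to H^{n-j}(X)$, which gives the first claim. The $q$-cells of $H$ correspond to the $(q+1)$-simplices of $X$ not in $K$, compatibly with incidences. Hence $H^q(H)=H^{q+1}(X,K)$, and the formulas follow from the exact sequence of the pair.
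\end{proof}

\subsection{Weights}\label{sec:weights}

Let $Q$ be a finite affine space over $\Z_2$. We filter the space $\FF(Q)$ of functions $Q\to\Z_2$ by polynomial degree, which we call \emph{weight}. The associated graded space is the exterior algebra on the linear forms on the direction space of $Q$. The following facts are clear in coordinates.
\begin{enumerate}
\item Pull-backs along affine maps do not increase weights.
\item Summing all values of a function kills the weights below $\dim Q$ and identifies $\gr_{\dim Q}\FF(Q)$ with $\Z_2$.
\item If $Q'$ is the quotient of $Q$ by a non-zero translation, then the \emph{transfer} $\FF(Q)\to\FF(Q')$, given by summation over the fibres, lowers weights by one. Pull-back and transfer form exact sequences
\[
0\to\gr_p\FF(Q')\to\gr_p\FF(Q)\to\gr_{p-1}\FF(Q')\to0.
\]
\end{enumerate}
This filtration is dual to the one used in \cite{BFMvH} and \cite{RS}.

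For a cochain complex $C$ with a finite increasing filtration by weights we write $E^{j,p}(C)=H^j(\gr_pC)$. This is the first page of a spectral sequence converging to $H^*(C)$, with differentials $d_r\colon E_r^{j,p}\to E_r^{j+1,p-r}$. A filtered chain map inducing an isomorphism on the first page is called a \emph{weight equivalence}. For example, let $J$ be the transfer $\FF(\Z_2)\to\Z_2$, viewed as a complex whose second term has degree and weight~$1$. By (3), the inclusion of the constant functions $\Z_2\to J$ is a weight equivalence.

For a face $G$ and a simplex $\sigma\subset G$ define the affine spaces
\[
X_{\sigma,G}=\bL_G,\qquad \tX_{\sigma,G}=L_G,\qquad
K_{\sigma,G}=\{\,a\in L_G\mid \epsilon(v)+a(v)=1\text{ for }v\in\sigma\,\}.
\]
By unimodularity, $K_{\sigma,G}$ has codimension $|\sigma|$ in $L_G$. If $Y$ is one of $X$, $\tX$ or $K$, then its simplicial cochain complex is
\[
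C^j(Y)=\bigoplus_{\dim\sigma=j}\FF\bigl(Y_{\sigma,G(\sigma)}\bigr).
\]
It is a filtered complex by (1). We abbreviate its first page to $E^{j,p}(Y)$.

\subsection{Face rings}\label{sec:face}

For a face $G$ let $S_G$ be the face ring of the triangulation $T_G$ of $G$, and let $A_G$ be its quotient by the forms $\theta_a$. Because $T_G$ is a ball, $S_G$ is Cohen--Macaulay. By unimodularity, the $\theta_a$ for $a$ in a basis of $L_G$ form a system of parameters and hence a regular sequence. We have $D^2=0$ and $D(\theta_af)=\theta_a(Df+\theta_af)$. So $D$ is a differential on each $A_G$, compatible with the restriction maps.

Write $A=A_P$, and let $\theta I$ be the sum of the ideals $\theta_aI$. By Hochster's theorem \cite[Thm.~II.7.3]{Stanley}, $I$ is the canonical module of $S$. Therefore $(I/\theta I)^{n+1}$ has dimension one, and the multiplication
\begin{equation}\label{eq:pairing}
A^i\times(I/\theta I)^{n+1-i}\to(I/\theta I)^{n+1}
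\end{equation}
is a perfect pairing.

The $x_\sigma$ with $\sigma$ interior span $I/\theta I$. Indeed, let $\mu\in I$ be a monomial with support $\sigma$ and let $v\in\sigma$. Choose $a$ with $a(v)=1$ that vanishes on $\sigma\setminus v$. The relation $\theta_a\mu$ then expresses $x_v\mu$ by monomials with larger support.

A \emph{wall} is an interior simplex $\tau$ with $n$ vertices. The two vertices $u$, $u'$ that complete it to an $n$-simplex satisfy
\begin{equation}\label{eq:wall}
u+u'=\sum_{v\in\tau}c_v\,v
\end{equation}
with integers $c_v$ whose sum is $2$. The relations $\theta_ax_\tau$ give $x_ux_\tau\equiv x_{u'}x_\tau$ and $x_vx_\tau\equiv c_v\,x_ux_\tau$ for $v\in\tau$. Thus all $n$-simplices give the same generator of $(I/\theta I)^{n+1}$, which justifies the definition of $\int$. Moreover, for any partition $\tau=\sigma\sqcup\sigma'$ we find
\begin{equation}\label{eq:entry}
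\int x_{\sigma'}\,Dx_\sigma=\epsilon(u)+\epsilon(u')+\sum_{v\in\tau}c_v\,\epsilon(v)+\sum_{v\in\sigma}c_v .
\end{equation}

Let $R\subset A$ be the image of $I$. It is stable under $D$.

\begin{lemma}\label{lem:rank}
The map $D\colon R^{q+1}\to R^{q+2}$ has rank $r_q$, and $r_q=r_{n-2-q}$.
\end{lemma}

\begin{proof}
The first claim holds because \eqref{eq:pairing} is perfect and the interior $x_\sigma$ span $I/\theta I$. For a wall $\tau$ we have $\int\Sq x_\tau=\sum_vc_v=0$. Since $\Sq$ preserves $\theta I$, it follows that $\int\Sq f=0$ for all $f\in I^n$. Now $x_{\sigma'}Dx_\sigma+x_\sigma Dx_{\sigma'}=\Sq(x_\sigma x_{\sigma'})$, so $B_{n-2-q}$ is the transpose of $B_q$.
\end{proof}

\section{Betti numbers}\label{sec:betti}

We first treat the copies of a face before they are glued, then carry out the gluing, and finally compare the result with the Hodge numbers.

\subsection{First step}

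Fix a face $G$. For $a\in L_G$ let $T_{G,a}$ be the full subcomplex of $T_G$ on the vertices $v$ with $\epsilon(v)+a(v)=1$. The sum over all $a$ of the augmented cochain complexes of these complexes, shifted by one degree, is the filtered complex
\[
C_G^i=\bigoplus_{\sigma\subset G,\ |\sigma|=i}\FF(K_{\sigma,G}).
\]
Here the empty simplex is included, with $K_{\varnothing,G}=L_G$. A basis is given by the indicator functions $[\sigma,a]$ of the points $a\in K_{\sigma,G}$. We give $A_G^i$ the weight $\dim G+1-i$.

\begin{proposition}\label{prop:key}
The map $\pi_G\colon C_G\to(A_G,D)$, $[\sigma,a]\mapsto x_\sigma$, is a weight equivalence. In particular,
\[
\bigoplus_{a\in L_G}\tilde H^{i-1}(T_{G,a})\cong H^i(A_G,D).
\]
\end{proposition}

For $\epsilon=0$ the last formula is closely related to the Bockstein computation of Cai--Choi \cite{CaiChoi}. The idea of combining the face ring with functions on a $2$-torus comes from the model in \cite{Franz}.

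\begin{proof}
Since $\epsilon(v)+a(v)=1$ for $v\in\sigma$, we have
\[
\pi_G\,d[\sigma,a]=\sum_{v\notin\sigma}\bigl(\epsilon(v)+a(v)\bigr)x_vx_\sigma
=(\epsilon+\theta_a)\,x_\sigma+\sum_{v\in\sigma}x_vx_\sigma=Dx_\sigma
\]
in $A_G$. So $\pi_G$ is a chain map. It is filtered by fact (2) of Section~\ref{sec:weights}.

Let $M_\sigma\subset M_G$ be the span of the vertices of $\sigma$, and let $v_\sigma$ be their exterior product. Then $\gr C_G=\bigoplus_\sigma\Lambda(M_G/M_\sigma)$, and the differential is a sum of projections. Consider the Koszul complex $S_G\otimes\Lambda M_G$ with the differential $\sum_vx_v\otimes(v\wedge-)$. It is graded by the weight, defined as exterior degree minus polynomial degree, and each weight has finite dimension. The map
\[
\iota\colon\gr C_G\to S_G\otimes\Lambda M_G,\qquad
\omega\mapsto x_\sigma\otimes(v_\sigma\wedge\omega)\quad\text{for }\omega\in\Lambda(M_G/M_\sigma),
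\]
is a chain map preserving weights.

Filter both sides by the size of the support of a monomial. Extending $\sigma$ to a basis of $M_G$, we see that the subquotient of the Koszul complex belonging to $\sigma$ is
\begin{equation}\label{eq:piece}
\Lambda(M_G/M_\sigma)\otimes\bigotimes_{v\in\sigma}\bigl(x_v\Z_2[x_v]\otimes\Lambda(v)\bigr).
\end{equation}
The cohomology of the factor indexed by $v$ is spanned by $x_v\otimes v$. Hence $\iota$ is a quasi-isomorphism. Because the parameters form a regular sequence, so is the projection of the Koszul complex onto $A_G\otimes\Lambda^{\dim G+1}M_G=A_G$. The composition of the two maps is $\gr\pi_G$, again by fact (2).
\end{proof}

\subsection{Second step}

Let $Y$ be one of $X$, $\tX$ or $K$. For a face $G$ define the complex
\[
C_G^j(Y)=\bigoplus_{\sigma\subset G,\ \dim\sigma=j}\FF(Y_{\sigma,G}),\qquad j\ge0.
\]
For a facet $F$ of $G$ there is a chain map $C_G(Y)\to C_F(Y)$, given by the transfer for $\sigma\subset F$ and by zero otherwise. These maps form a double complex. We write $\Tot(Y)=\bigoplus_GC_G(Y)$ for the total complex, in which both degrees and weights of $C_G(Y)$ are raised by $\codim G$.

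\begin{lemma}\label{lem:descent}
The pull-back $C(Y)\to C_P(Y)\subset\Tot(Y)$ is a weight equivalence.
\end{lemma}

\begin{proof}
It is a chain map because transfers kill pull-backs. Filter both sides by the dimension of $\sigma$. Fix $\sigma$, and let $c$ be the codimension of $G(\sigma)$. The faces containing $\sigma$ are the intersections of subsets of the $c$ facets $F\supset G(\sigma)$. We can write $Y_{\sigma,P}=Y_{\sigma,G(\sigma)}\times\Z_2^c$ so that the $\nu_F$ are the coordinate translations of the second factor. The subquotient of $\Tot(Y)$ belonging to $\sigma$ is then $\FF(Y_{\sigma,G(\sigma)})\otimes J^{\otimes c}$, and the claim follows.
\end{proof}

For $Y=X$ or $\tX$, the space $Y_{\sigma,G}$ does not depend on $\sigma$. The $0$-cochains that are constant along each $T_G$ form subcomplexes
\[
U(X)=\bigoplus_G\FF(\bL_G)\subset\Tot(X),\qquad U(\tX)=\bigoplus_G\FF(L_G)\subset\Tot(\tX).
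\]
Both inclusions are weight equivalences because each $T_G$ is contractible.

Put $\beta_j=b_{2j}(X_\C)$. For a filtered complex $C$ let $\chi_p(C)$ be the Euler characteristic of $\gr_pC$, and write $\chi_p(Y)=\chi_p(C(Y))$. The first part of the next lemma is the maximality of $X$, compare \cite{BFMvH}.

\begin{lemma}\label{lem:ambient}\leavevmode
\begin{enumerate}
\item $E^{j,p}(X)=0$ for $p\ne j$, and $E^{j,j}(X)=H^j(X)$ has dimension $\beta_j$.
\item $E^{j,p}(\tX)=0$ unless $p=j$ or $p=j+1$. The map $E^{j,j}(X)\to E^{j,j}(\tX)$ is surjective, and $\chi_p(\tX)=(-1)^p(\beta_p-\beta_{p-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a generic linear function on $P$, and filter $U(X)$ by the highest vertex of $G$. If a vertex has $i$ descending edges, then its subquotient is $J^{\otimes i}$, with degree and weight raised by $n-i$. It contributes one class, of degree and weight $n-i$. There are $\beta_{n-i}$ such vertices \cite[Sec.~5.2]{Fulton}. As all classes lie on the diagonal, no cancellation is possible. This proves (1).

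Pull-back and transfer give exact sequences
\[
0\to\gr_pC(X)\to\gr_pC(\tX)\to\gr_{p-1}C(X)\to0,
\]
from which (2) follows.
\end{proof}

Let $\AA=\bigoplus_GA_G$, with differential the sum of $D$ and of the restriction maps to all facets of $G$. We give $A_G^i$ the degree $i+\codim G$ and the weight $n+1-i$.

\begin{proposition}\label{prop:K}
There is an isomorphism $H^i(\AA)\cong H_{n-i}(X\setminus H)$. Moreover:
\begin{enumerate}
\item $E^{j,p}(K)=0$ for $j+p>n$.
\item The restriction $E^{j,p}(\tX)\to E^{j,p}(K)$ is an isomorphism for $j+p<n$.
\item For $j+p=n$ there is an exact sequence
\[
0\to E^{j,p}(\tX)\to E^{j,p}(K)\xrightarrow{\ \pi\ }R^{j+1}\to0,
\]
and $\pi\,d_1=D\,\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The complexes $C_G$ from the first step also form a double complex under the transfers. The terms with $\sigma=\varnothing$ make up $U(\tX)$ and the others $\Tot(K)$. So the total complex is the shifted mapping cone of the restriction $U(\tX)\to\Tot(K)$.

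A transfer sends $[\sigma,a]$ to $[\sigma,a|_{M_F}]$ if $\sigma\subset F$, and to $0$ otherwise. Hence the maps $\pi_G$ take transfers to restrictions. By Proposition~\ref{prop:key} they combine to a weight equivalence from the cone to $\AA$. Using Lemma~\ref{lem:descent} and Lefschetz duality, we obtain
\[
H^i(\AA)=H^i(\tX,K)=H_{n-i}(hK)=H_{n-i}(X\setminus H).
\]
We also obtain long exact sequences
\[
E^{j,p}(\AA)\to E^{j,p}(\tX)\to E^{j,p}(K)\to E^{j+1,p}(\AA).
\]
The space $A_G^i$ has degree plus weight equal to $n+1+\codim G$. So $E^{m,p}(\AA)$ vanishes for $m+p\le n$, and it is a subspace of $A^m$ for $m+p=n+1$. This proves (2). It also gives the sequence in (3), with $A^{j+1}$ in place of $R^{j+1}$ and without the final zero. The map $\pi$ is induced by the filtered chain map
\begin{equation}\label{eq:pi}
C^j(K)\to C_P^{j+1}\xrightarrow{\ \pi_P\ }A^{j+1},
\end{equation}
whence $\pi\,d_1=D\,\pi$.

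For a $j$-simplex $\sigma$, the dimension of $K_{\sigma,G(\sigma)}$ is at most $n-j$, with equality exactly if $\sigma$ is interior. This proves (1). It also shows that $\gr_{n-j}C^j(K)$ has one basis element for each interior $j$-simplex $\sigma$. This element is a cocycle, and $\pi$ sends it to $x_\sigma$. So the image of $\pi$ is $R^{j+1}$.
\end{proof}

\begin{corollary}\label{cor:upper}
For $j>n/2$ we have $H^j(K)\cong H^{j+1}(R,D)$. For $j=n/2$ the cokernel of $H^j(X)\to H^j(K)$ is isomorphic to $H^{j+1}(R,D)$.
\end{corollary}

\begin{proof}
Write $Z^j=E^{j,n-j}(K)$, and let $N^j\subset Z^j$ be the kernel of $\pi$. Let $j\ge n/2$. By Proposition~\ref{prop:K} and Lemma~\ref{lem:ambient}, the only possibly non-zero term of the first page in degree $j$ is $Z^j$, and in degree $j-1$ no weight exceeds $n-j+1$. Hence
\[
H^j(K)=\ker\bigl(d_1\colon Z^j\to Z^{j+1}\bigr)\big/d_1Z^{j-1}.
\]
Lemma~\ref{lem:ambient} gives $N^i=0$ for $i>n/2$, in particular $N^{j+1}=0$. Thus $\pi$ identifies $H^{j+1}(R,D)$ with the quotient of $H^j(K)$ by the image of $N^j$. This settles the case $j>n/2$. For $j=n/2$, both $H^j(X)$ and $H^j(K)$ are concentrated in weight $j$, and $H^j(X)=E^{j,j}(X)$ maps onto $N^j$.
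\end{proof}

\subsection{Third step}

The following computation is in the manner of Danilov--Khovanskii \cite{DK}. It includes Bertrand's formula for $\chi(H)$.

\begin{lemma}\label{lem:hodge}
We have $\chi(H)=\sum_q(-1)^q\eta_q$. For $n/2\le q\le n-1$ we have
\[
\eta_q=\dim R^{q+1}+\beta_{q+1}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal L=\mathcal O(H_\C)$, and write $\Omega^p$ and $\Omega_H^p$ for the sheaves of $p$-forms on $X_\C$ and $H_\C$. Abbreviate $\Omega^p(\log H_\C)$ to $\Omega^p_{\log}$. The standard exact sequences
\begin{gather}
0\to\Omega^p\to\Omega^p_{\log}\to\Omega_H^{p-1}\to0,\label{eq:residue}\\
0\to\Omega^{p}_{\log}\otimes\mathcal L^{-1}\to\Omega^p\to\Omega_H^{p}\to0\notag
\end{gather}
imply that
\[
\chi(\Omega^{p}_{\log}\otimes\mathcal L^i)+\chi(\Omega^{p-1}_{\log}\otimes\mathcal L^{i-1})
=\chi(\Omega^{p}\otimes\mathcal L^i)+\chi(\Omega^{p-1}\otimes\mathcal L^i).
\]
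For $i\ge1$ it is known that $\chi(\Omega^p\otimes\mathcal L^i)=\sum_m\binom{\dim G(m)}{p}$, see \cite{DK} or \cite[Sec.~9.3--9.4]{CLS}. Here $m$ runs through the lattice points of $iP$, and $G(m)$ is the smallest face containing $m/i$. A telescoping sum therefore gives, for $p\ge0$,
\[
\chi(\Omega^p_{\log})=\sum_{i\ge1}(-1)^{i-1}\sum_{m\in iP}\binom{\dim G(m)+1}{p+i}.
\]
Since $T$ is unimodular, the lattice points of $iP$ correspond to the monomials of degree $i$ in $S$. Up to sign, the terms with support $\sigma$ add up to the Euler characteristic in weight $p$ of the complex \eqref{eq:piece} for $G=G(\sigma)$. Their sum is therefore $(-1)^{\dim\sigma}\dim\gr_p\FF(K_{\sigma,G(\sigma)})$. We conclude that $\chi(\Omega^p_{\log})=\chi_p(K)$. Together with \eqref{eq:residue} this shows
\begin{equation}\label{eq:chi}
\chi(\Omega_H^{p-1})=\chi_p(K)-(-1)^p\beta_p .
\end{equation}
Summing over $p\ge0$ and using Lemma~\ref{lem:HK}, we get the first claim.

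Now let $p=n-q\le q$. By Proposition~\ref{prop:K} and Lemma~\ref{lem:ambient},
\[
\chi_p(K)=\chi_p(\tX)+(-1)^q\dim R^{q+1}=(-1)^p(\beta_p-\beta_{p-1})+(-1)^q\dim R^{q+1}.
\]
The Lefschetz hyperplane theorem and Serre duality give
\[
\chi(\Omega_H^{p-1})=(-1)^{p-1}\beta_{p-1}+(-1)^qh^{p-1,q}(H_\C),\qquad
\eta_q=h^{p-1,q}(H_\C)+\beta_{q+1}.
\]
Comparison with \eqref{eq:chi} shows that $h^{p-1,q}(H_\C)=\dim R^{q+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume first that $n/2\le q\le n-1$. By Lemma~\ref{lem:HK} we have $t_{q+1}=k_{n-1-q}$, and also $t_q=k_{n-q}$ if $q>n/2$. If $q=n/2$, then $k_{n-q}=0$ by convention. In both cases Corollary~\ref{cor:upper} and Lemma~\ref{lem:rank} give
\[
b_q(K)-t_q=\dim R^{q+1}-r_{q-1}-r_q-k_{n-q}.
\]
Lemmas~\ref{lem:HK} and~\ref{lem:hodge} now yield the formula, because $k_q=k_{q+1}=0$.

Both sides of the formula are invariant under $q\mapsto n-1-q$, by Poincar\'e duality, Serre duality and Lemma~\ref{lem:rank}. Both vanish outside $0\le q\le n-1$, since $k_0=0$. This leaves only the degree $q=(n-1)/2$ for odd $n$. It follows from the others because, by Lemma~\ref{lem:hodge}, the two sides have the same alternating sum.

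For $n=2$ the only number to consider is $k_0=0$. In general, a class that vanishes on $H$ is annihilated by the Poincar\'e dual of $H$. For odd degree in $\RP^n$ this dual is $w$, so all $k_q$ vanish.
\end{proof}

Corollary~\ref{cor:haas} follows at once. Indeed, $H_\C$ has torsion-free cohomology by the Lefschetz theorem, so its mod~$2$ Betti sum is $\sum_q\eta_q$.

\begin{remark}\label{rem:k}
For $j>n/2$ the isomorphism of Corollary~\ref{cor:upper} is induced by \eqref{eq:pi}. Therefore $k_{n-j}$ is the dimension of the subspace of $H^{j+1}(R,D)$ spanned by the classes
\[
\sum_{\sigma}\Bigl(\sum_{a\in K_{\sigma,P}}\xi(\sigma,a)\Bigr)\,x_\sigma .
\]
Here $\sigma$ runs through the interior $j$-simplices and $\xi$ through cocycles representing a basis of $H^j(X)$.
\end{remark}

\begin{example}
Let $P$ be reflexive with interior lattice point $o$, and let $T$ be a cone with apex $o$. The fan over the boundary of $T$ defines a smooth complete toric variety $X^\vee$, and $A=H^*(X^\vee)$ with halved degrees. We have $I=x_oS$, and $x_o$ equals the first Chern class $c_1$ in $A$. The form underlying the matrices $B_q$ becomes
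\[
\int x_o\alpha'\,D(x_o\alpha)=\bigl\langle c_1\,\alpha'\,(\Sq\alpha+(c_1+\epsilon)\,\alpha),\,[X^\vee]\bigr\rangle .
\]
The factor $c_1$ restricts the integral to the anticanonical class, that is, to the mirror of $H_\C$. For $n=4$ and a divisor class $\alpha$ we meet the map $\alpha\mapsto\alpha^2+(c_1+\epsilon)\alpha$. Maps of this form appear in \cite{AP} and \cite{Matessi}.
\end{example}

\section{Maximality and degeneration}\label{sec:appl}

\subsection{Maximal patchworks}

\begin{example}
Let $n=2$. Call an interior edge $\tau$ \emph{twisted} if \eqref{eq:entry} equals $1$ when $\sigma$ is one of its endpoints. The choice of endpoint does not matter because the two numbers $c_v$ have the same parity. An off-diagonal entry of $B_0$ is $1$ exactly if the two interior vertices are joined by a twisted edge. The relation $\theta_h=\sum_vx_v$ shows that the diagonal entry at $v$ is the parity of the number of twisted edges at $v$. So $H$ is maximal if and only if every interior vertex lies on an even number of twisted edges and no twisted edge joins two interior vertices. This is Haas' criterion.
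\end{example}

Every unimodular triangulation of a polygon carries a maximal sign distribution, namely Harnack's. The situation changes in higher dimensions.

\begin{proposition}\label{prop:obstruction}
The sign distributions for which all $B_q$ vanish form either the empty set or a coset of the space of linear forms annihilating $R$. If there is one, then the following hold.
\begin{enumerate}
\item The square of every linear form annihilates $R$.
\item If $\tau$ is a wall and $v\in\tau$ is such that $\tau\setminus v$ contains two disjoint interior simplices, then the coefficient $c_v$ in \eqref{eq:wall} is even.
\item If a wall has three vertices in the interior of $P$, then $u\equiv u'$ modulo $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rank}, all $B_q$ vanish exactly if $D=0$ on $R$. This gives the first claim. For a linear form $x$ and $f\in R$ we have $x^2f=D(xf)+x\,Df$, which proves (1). For (2), write $\tau\setminus v=\sigma\sqcup\sigma'$ with both parts interior. By \eqref{eq:entry}, the entries for the pairs $(\sigma\cup v,\sigma')$ and $(\sigma,\sigma'\cup v)$ differ by $c_v$. In case (3), part (2) applies to every $v\in\tau$.
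\end{proof}

\subsection{Patchworks avoiding linear subspaces}

We use the theorem of Knudsen--Mumford--Waterman \cite[Ch.~III, Thm.~4.1]{KKMS} in the following form. Given a convex subdivision of a lattice polytope into lattice polytopes, some integral dilate of it is refined by a convex unimodular triangulation.

For the simplex $P=\{m\in\R_{\ge0}^{n+1}\mid m_0+\dots+m_n=d\}$ with $d$ even, the construction of Section~\ref{sec:prelim} reads as follows. We have
\[
X=\{\,y\in\R^{n+1}\mid|y_0|+\dots+|y_n|=d\,\}/{\pm1}=\RP^n,
\]
and $y$ lies over the point $m\in P$ with $m_i=|y_i|$. The double cover $\tX$ is trivial. On one of its sheets the vertex $y$ has the sign
\begin{equation}\label{eq:sign}
\epsilon(m)+\sum_{y_i<0}m_i .
\end{equation}
Accordingly, $H$ divides $X$ into two closed parts $X_0$ and $X_1$, where $X_s$ contains the vertices of sign $s$.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
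Put $e=n-\ell$ and consider the linear subspaces
\begin{align*}
\Pi_0&=\{\,y_0+\dots+y_e=0,\ \ y_i=0\text{ for }i>e\,\},\\
\Pi_1&=\{\,5y_{e-1}+y_e+\dots+y_n=0,\ \ y_i=0\text{ for }i<e-1\,\}
\end{align*}
of $\RP^n$. Their dimensions are $n-1-\ell\ge\ell$ and $\ell$. Their images in $P$ are disjoint. Indeed, a common point would have only the coordinates $m_{e-1}$ and $m_e$ non-zero, and it would satisfy both $m_{e-1}=m_e$ and $5m_{e-1}=m_e$.

Cut $P$ along all hyperplanes
\[
\pm m_0\pm\dots\pm m_e=0\qquad\text{and}\qquad\pm5m_{e-1}\pm m_e\pm\dots\pm m_n=0 .
\]
This subdivision is convex, as the sum of the absolute values of these linear forms shows, and its vertices are rational. Hence, for a suitable $d$ divisible by $4$, it is refined by a convex unimodular triangulation $T$. Then $\Pi_0$ and $\Pi_1$ are subcomplexes of $X$. Choose $\epsilon$ so that $\epsilon=s$ on the lattice points in the image of $\Pi_s$.

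Let $y$ be a vertex of $\Pi_s$, and write the first defining equation of $\Pi_s$ as $\sum_i\gamma_iy_i=0$. We have $\gamma_i\equiv1\pmod4$ whenever $y_i\ne0$. So
\[
2\sum_{y_i<0}\gamma_im_i=\sum_i\gamma_im_i\equiv d\equiv0\pmod 4,
\]
and the sum in \eqref{eq:sign} is even. Thus all vertices of $\Pi_s$ have the sign $s$, which means that $\Pi_s\subset X_s\setminus H$.

Since $H$ lies in $\RP^n\setminus\Pi_0\simeq\RP^\ell$, the class $w^{\ell+1}$ vanishes on $H$. On the other hand, $w^\ell$ is non-zero on both $X_0$ and $X_1$. So the pair $(w^\ell,0)\in H^\ell(X_0)\oplus H^\ell(X_1)$ does not come from $H^\ell(X)$. By the Mayer--Vietoris sequence, $w^\ell$ is non-zero on $H$. This proves the first claim.

The second claim follows by an argument that is also behind Chenal's reformulation of the conjecture \cite{Chenal1}. The spectral sequence of \cite{RS} converges to $H_*(H)$ and has differentials $\partial^r\colon E^r_{q,p}\to E^r_{q-1,p+r}$. Its first page is the mod~$2$ tropical homology of the tropical hypersurface dual to $T$. By \cite{RS} and \cite{ARS}, we have $\dim E^1_{q,p}=h^{p,q}(H_\C)$.

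The filtration is spanned by the affine subspaces of given dimension in the sets of orthants met by the cells of $H$. Allowing all orthants gives a spectral sequence for $X$, together with a morphism of spectral sequences that converges to $H_*(H)\to H_*(X)$. The first page for $X$ is the tropical homology of projective space. It lies on the diagonal, so that this spectral sequence degenerates. By the tropical Lefschetz theorem \cite{ARS}, the morphism is an isomorphism on $E^1_{q,p}$ for $p+q<n-1$.

Now let $\ell<q<(n-1)/2$. If the generator of $E^1_{q,q}$ were a permanent cycle, it would be represented by a cycle of $H$ with non-zero image in $H_q(\RP^n)$. This is impossible because $w^q$ vanishes on $H$. So the generator supports a non-zero differential $\partial^r$. The target $E^r_{q-1,q+r}$ is off the diagonal and can be non-zero only if $(q-1)+(q+r)=n-1$. Hence $r=n-2q$.
\end{proof}

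\begin{remark}
For $\ell=0$ the patchwork misses the hyperplane $\Pi_0$, so it is a compact hypersurface of an affine chart. The proof prescribes the signs only on the images of $\Pi_0$ and $\Pi_1$. It gives no useful bound on the degree.
\end{remark}

\end{document}
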